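\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\aaa}{{\mathbb A}}
\newcommand{\vv}{{\mathbb V}}
\newcommand{\Aa}{{\mathscr A}}
\newcommand{\Bb}{{\mathscr B}}
\newcommand{\Ll}{{\mathscr L}}
\newcommand{\Oo}{{\mathscr O}}
\newcommand{\Tt}{{\mathscr T}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\FIsoc}{{\bf FIsoc}}
\newcommand{\FMod}{{\bf FMod}}
\newcommand{\Alg}{{\bf Alg}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
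\newcommand{\Spec}{{\rm Spec}}
\newcommand{\MC}{{\rm MC}}
\newcommand{\an}{{\rm an}}
\newcommand{\rig}{{\rm rig}}
\newcommand{\dd}{{\rm d}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Kbar}{\overline{K}}

\begin{document}

\title[The stack of overconvergent $F$-isocrystals]
{Algebraicity of the stack of overconvergent $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the overconvergent $F$-isocrystals on a smooth variety over a finite field, with coefficients in
a $p$-adic Banach algebra $A$, are the $A$-points of an algebraic stack. This stack is a disjoint union of
quotients of affine schemes of finite type by general linear groups. We assume no properness, no liftability,
no bound on the ramification and no finiteness condition on $A$. It follows that overconvergent
$F$-isocrystals form a rigid analytic Artin stack, and that an irreducible one with coefficients in $\cc_p$,
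or in any larger complete algebraically closed field, is a constant twist of one defined over a finite extension of $\qq_p$.
The proof uses a Maurer-Cartan equation whose linearization is contractible modulo compact operators,
together with the theory of weights.
\end{abstract}

\maketitle

\section{Introduction}

Recall that an {\em overconvergent $F$-isocrystal} on a smooth affine variety over $k=\ff_q$ is a vector bundle with
integrable connection on the generic fiber of a weakly complete lift, together with a horizontal isomorphism from
its Frobenius pullback. These objects glue over any smooth variety $X$. They are the $p$-adic counterparts
of lisse Weil sheaves, and on a curve they are the parameters in Abe's Langlands correspondence \cite{Abe}.
The $q$-power Frobenius is linear over $K=W(k)[1/p]$, so the definition makes sense with coefficients
in any commutative Banach $K$-algebra $A$. We get a category $\FIsoc(X,A)$, and the problem considered here is to
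determine the moduli functor $A\mapsto \FIsoc(X,A)$.

For $\ell\neq p$, moduli stacks of $\ell$-adic Weil sheaves on a curve were constructed by Zhu \cite{Zhu} and by
Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky \cite{AGKRRV}. They form the spectral side of the
categorical Langlands conjectures for function fields. An $\ell$-adic family is a continuous representation of
one fixed group. For $\ell=p$ an analytic family is a system of differential equations depending on parameters,
and it doesn't come with an action of a group. One can define {\em algebraic} families by means
of the Tannakian category of isocrystals, in the manner of \cite{AGKRRV}, but then one has to find out whether there are any others.

The closest earlier work is that of Oh and Shimizu \cite{OhShimizu}. For $X$ proper and liftable they construct an adic stack of
isocrystals, on which the $F$-isocrystals appear as fixed points of Frobenius pullback; see also \cite{Lefschetz}.
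When $X$ is not proper, the connections on a given bundle depend on infinitely many parameters.
Agrawal \cite{Agrawal} studied infinitesimal deformations of overconvergent isocrystals on open subsets of the projective line,
without Frobenius structure, and pointed out that these don't seem to be the points of an algebraic stack.
Over a $p$-adic local field, Mikami \cite{Mikami} has recently proved the conjecture of Emerton, Gee and Hellmann \cite{EGH} that
$(\varphi,\Gamma)$-modules over the Robba ring form a rigid analytic Artin stack. Qin \cite{Qin} describes
overconvergent $F$-isocrystals in terms of perfect complexes on an analytic stack attached to $X$.
To our knowledge, representability of their moduli functor has remained open for affine curves, even on affinoid algebras.

Our main result, Theorem \ref{main}, says that every analytic family is algebraic.
There is an Artin stack over $K$
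$$
\Ll_n(X)=\coprod_{\Sigma}\, [Z_{\Sigma}/GL_r],
$$
with each $Z_{\Sigma}$ affine of finite type, such that for every Banach algebra $A$ the groupoid of objects of rank $n$ in $\FIsoc(X,A)$
is $\Ll_n(X)(\Spec\, A)$. Thus the category $\FIsoc(X,A)$ depends only on the abstract $K$-algebra $A$.
The variety $X$ is smooth of any dimension, and the ramification at infinity is unrestricted.

Taking $A$ affinoid, we find that overconvergent $F$-isocrystals form a rigid analytic Artin stack. The theorem also applies
to perfectoid algebras and to large fields. For example, the coefficients of a connection over $\cc_p$
could a priori involve infinitely many independent transcendental numbers. Corollary \ref{fields} says that
for an irreducible $F$-isocrystal the only transcendental parameter is the scalar by which Frobenius can be multiplied.
The Frobenius structure is needed for all of this, as the example at the end of the paper shows.

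The proof has three parts. In \S \ref{sec-alg} we construct $\Ll_n(X)$. Isocrystals are modules over a pro-finite-dimensional algebra, and
Frobenius acts on its radical with weights of a single sign. This forces a fixed power of the radical to act by zero in any
algebraic family of rank $n$. The use of weights for such a purpose is familiar in the $\ell$-adic case \cite{Pridham}, \cite{AGKRRV}.
Here it rests on the theorems of Kedlaya, Abe and Abe-Esnault recalled in \S \ref{facts}.

In \S \ref{sec-affinoid} we treat families on affine space over an affinoid algebra.
The compactness of Dwork's operator $\psi$, as used by Monsky \cite{Monsky}, shows that horizontal sections are the solutions of
finitely many linear equations in finitely many unknowns. Since the nilpotence bound is the same on all
infinitesimal neighborhoods of a point of the base, we can pass from these neighborhoods to the whole family.

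That argument needs classical points, and a general Banach algebra may have none. In \S \ref{sec-mc} we show that any family
is pulled back from an affinoid algebra. The connection and the Frobenius matrix together solve a Maurer-Cartan equation, and the
associated complex is contractible modulo compact operators. After a gauge transformation the solution is therefore an analytic function of
finitely many elements of $A$. Reducing a Maurer-Cartan problem to a finite-dimensional one goes back to Kuranishi \cite{Kuranishi};
see \cite{GoldmanMillson} and \cite{Simpson} for connections on complex varieties, and \cite{Mikami} for $(\varphi,\Gamma)$-modules.
Finally, in \S \ref{sec-main} we pass from affine space to $X$ by Kedlaya's device of finite \'etale covers
\cite{KedlayaCovers}, \cite{KedlayaFinite}.

We consider only underived stacks, and coefficients of characteristic zero. Integral models are not discussed.

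\section{$F$-isocrystals with Banach coefficients}

Put $W=W(k)$ and $K=W[1/p]$, with $|p|=1/p$.
Throughout, $X$ is a smooth, separated, geometrically connected $k$-scheme of finite type and dimension $d$, and $F:X\rightarrow X$ is the $q$-power
Frobenius. A {\em Banach algebra} is a commutative $K$-algebra complete for a submultiplicative ultrametric norm with $\|1\|\leq 1$.
Replacing the norm by an equivalent one, we may assume that it takes values in $|K|$.
Up to equivalence of norms, every Banach space over $K$ has an orthonormal basis \cite{Serre}. Hence the functor $-\hot_K A$ preserves kernels of bounded maps,
and a bounded surjection of Banach spaces has a bounded linear section.

\subsection{Frames}

A {\em frame} is a flat, weakly complete, weakly finitely generated $W$-algebra $B$ such that $B/p$ is smooth, together with a $k$-morphism
$u:\Spec(B/p)\rightarrow X$. Morphisms of frames are $W$-algebra maps compatible with the maps to $X$. See \cite{vdPut} for the lifting properties of
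these algebras. Choose a surjection $W[x_1,\ldots,x_s]^{\dagger}\rightarrow B$. For $\lambda>1$ in $p^{\qq}$, let $B_{\lambda}$ be the
image of $K\langle x/\lambda\rangle$ in $B[1/p]$, which is an affinoid algebra. Put
$$
B_{\lambda,A}:=B_{\lambda}\hot_K A,\qquad B_A:=\bigcup_{\lambda>1}B_{\lambda,A}.
$$
A morphism $B\rightarrow B'$ maps each $B_{\lambda}$ continuously into some $B'_{\lambda'}$. So $B_A$ is independent of the choice, and functorial in $B$ and $A$.

Say that an open subset of $X$ is {\em small} if it is nonempty, affine, and has an \'etale map to $\aaa^d$. Small open sets cover $X$ and are stable under
finite intersections.

\begin{definition}
A {\em crystal} $E$ with coefficients in $A$ assigns a finite projective $B_A$-module $E(B,u)$ to each frame for which $u$ factors through a small open set,
with transitive base change isomorphisms for morphisms of frames. Put $(F^*E)(B,u):=E(B,F\circ u)$. Let $\FIsoc(X,A)$ be the category of
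crystals $E$ provided with an isomorphism $\Phi:F^*E\rightarrow E$.
\end{definition}

By construction $\FIsoc(X,A)$ is the limit of the categories $\FIsoc(U,A)$ over the small open sets $U$. For a finite extension of $K$
it is the usual category of overconvergent $F$-isocrystals; this will also be a special case of Theorem \ref{main}.

\subsection{Frobenius modules}

Let $B$ be a frame lifting a small open set $U$, and let $\sigma:B\rightarrow B$ lift $F$. A {\em Frobenius module} is a finite projective
$B_A$-module $E$ with an $A$-linear integrable connection $\nabla$ and a horizontal isomorphism $\Phi:\sigma^*E\rightarrow E$.
Denote their category by $\FMod(B,A)$.

\begin{lemma}
\label{evaluation}
Evaluation on $B$ gives a fully faithful functor
$$
\FIsoc(U,A)\rightarrow\FMod(B,A).
$$
\end{lemma}
\begin{proof}
Choose $t_1,\ldots,t_d\in B$ lifting \'etale coordinates. Let $B^{(1)}$ be the weak completion of $B[T_1,\ldots,T_d]$.
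Let $p_0:B\rightarrow B^{(1)}$ be the inclusion, and let $p_1$ be the unique map congruent to $p_0$ modulo $p$ with $p_1(t_j)=t_j+pT_j$.
Every frame $B'$ over $U$ receives a morphism from $B$. Two such morphisms $f,g$ factor through $p_0,p_1$, by sending $T_j$ to $(g(t_j)-f(t_j))/p$.
So a morphism of crystals is the same thing as a morphism of their values on $B$ which commutes with the transition isomorphisms $p_1^*E\cong p_0^*E$.

Modulo the powers of $(T)$ the transition isomorphism is a stratification. In characteristic zero, this is the Taylor series of a unique integrable connection.
Since $B^{(1)}_A\subset B_A[[T]]$, a map commutes with the transition isomorphisms if and only if it is horizontal.
Finally, $(F^*E)(B)=\sigma^*E(B)$ with the pullback connection.
\end{proof}

\subsection{Results on isocrystals}
\label{facts}

Let $\Tt(X)$ be the category of overconvergent isocrystals on $X/K$, without Frobenius structure. Fix an isomorphism $\iota:\Kbar\cong\cc$.
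An $F$-isocrystal is {\em pure of weight $w$} if, at each closed point $y$, the Frobenius eigenvalues have $\iota$-absolute value $q^{w\deg(y)/2}$.
We use the following known results.

\begin{enumerate}
\item[(T1)] $\Tt(X)$ is a Tannakian category over $K$. For a finite \'etale map $f:U\rightarrow U'$, the functor $f_*$ identifies $\Tt(U)$ with the
category of $f_*\Oo$-modules in $\Tt(U')$ \cite{Crew}. The categories $\Tt(U)$ satisfy Zariski descent, and $F^*$ is an autoequivalence \cite{Lazda}.

\item[(T2)] An object $P$ of $\Tt(X)$ has a value $P(B)$ on every frame, compatibly with morphisms of frames, and $P\mapsto P(B)$ is an exact tensor functor.
If $X$ is affine and $B$ lifts $X$, this functor is fully faithful into modules with integrable connection. Its essential image contains the connection underlying
any object of $\FMod(B,K)$ \cite[\S 2.5]{Berthelot}, \cite{LeStum}.

\item[(T3)] For $U\subset X$ dense and open, the restriction $\Tt(X)\rightarrow\Tt(U)$ is fully faithful, and its essential image is stable under subobjects
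\cite[5.2.1, 5.3.1]{KedlayaSS}.

\item[(T4)] We have $\Ext^1(P,P')=H^1_{\rig}(X,P^{\vee}\otimes P')$ \cite{CLS}. The rigid cohomology of an overconvergent $F$-isocrystal is finite-dimensional
\cite{KedlayaFinite}. If the $F$-isocrystal is pure of weight $0$, the Frobenius eigenvalues on $H^1_{\rig}$ have $\iota$-absolute value at least $q^{1/2}$
\cite{KedlayaWeil}, \cite{AbeCaro}.

\item[(T5)] An absolutely irreducible overconvergent $F$-isocrystal, with coefficients in a finite extension of $K$, is pure of some real weight
\cite{Abe}, \cite{AbeEsnault}, \cite{KedlayaComp}.
\end{enumerate}

\section{The stack of algebraic families}
\label{sec-alg}

\subsection{Algebraic families}

Let $R$ be a commutative $K$-algebra, and let $M$ be an object of ${\rm Ind}\,\Tt(X)$ with an action of $R$. A fiber functor over a nonzero $K$-algebra $C$
sends $M$ to a $C\otimes_KR$-module. Say that $M$ is {\em locally free} if this module is finite projective. Any two fiber functors are locally isomorphic for the
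fpqc topology \cite[1.12]{Deligne}, so neither this condition nor the rank depends on the fiber functor.

\begin{definition}
An {\em algebraic family} over $R$ is a locally free $M$ together with an $R$-linear isomorphism $\Phi:F^*M\rightarrow M$.
Let $\Alg(X,R)$ be the category of these, and let $\Ll_n(X)(\Spec\, R)$ be the groupoid of those of rank $n$.
\end{definition}

If $A$ is a Banach algebra, an algebraic family over $A$ has a {\em realization} $M^{\an}\in\FIsoc(X,A)$, defined by
$$
M^{\an}(B):=M(B)\otimes_{B_K\otimes_K A}B_A.
$$

Fix a closed point $x\in X$. Let $\omega(P)$ be the fiber of $P$ at $x$, viewed as a vector space over $K$. Its dimension is $\deg(x)$ times the rank.
The functor $\omega$ is exact and faithful, so it identifies $\Tt(X)$ with the category of finite-dimensional continuous modules over the
pro-finite-dimensional algebra $\Lambda:=\End(\omega)$ \cite[\S 2]{DeligneMilne}.
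There is a canonical $K$-linear isomorphism $\omega\circ F^*\cong\omega$. By (T1) it defines an automorphism $\tau$ of $\Lambda$, such that
$a\in\Lambda$ acts on $\omega(F^*P)$ as $\tau(a)$ acts on $\omega(P)$.

In these terms an algebraic family is a triple $(V,\rho,\Phi)$. Here $V=\omega(M)$ is a finite projective $R$-module,
$\rho:\Lambda\rightarrow\End_R(V)$ is a homomorphism with open kernel, and $\Phi\in GL(V)$ satisfies
\begin{equation}
\label{relation}
\rho(\tau(a))=\Phi^{-1}\rho(a)\Phi.
\end{equation}
The kernel is open because $V$ is finitely generated over $R$ and each vector has open annihilator.

A {\em type} will mean a finite set $\Sigma$ of isomorphism classes of simple objects of $\Tt(X)$ which is stable under $F^*$.
Let $\Lambda_{\Sigma}$ be the quotient of $\Lambda$ corresponding to the objects whose constituents all belong to $\Sigma$. Let $J$ be its radical,
and write $J^c$ for the closure of the $c$-th power of $J$. The automorphism $\tau$ acts on all of these.
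By \eqref{relation} the kernel of $\rho$ is stable under $\tau$. Hence the simple modules of the finite-dimensional algebra $\rho(\Lambda)$ form a type $\Sigma$,
and $\rho$ factors through $\Lambda_{\Sigma}$.

\subsection{Weights on the radical}

\begin{lemma}
\label{weights}
For any type $\Sigma$, the algebras $\Lambda_{\Sigma}/J^c$ are finite-dimensional. Every eigenvalue $\alpha$ of $\tau$ on $J/J^2$ satisfies $|\iota\alpha|>1$.
\end{lemma}
\begin{proof}
Let $S$ be the semisimple isocrystal corresponding to the left module $\Lambda_{\Sigma}/J$. The map $\tau^{-1}$ is a Frobenius structure on $S$.
We claim that $S$ is pure of weight $0$.

Choose a multiple $m$ of $\deg(x)$ and a finite extension $L$ of $W(\ff_{q^m})[1/p]$, such that the simple constituents $S_i$ of $S\otimes L$ are absolutely simple
and admit isomorphisms $\Phi_i:(F^m)^*S_i\rightarrow S_i$. Then $(S_i,\Phi_i)$ is an absolutely irreducible $F$-isocrystal on $X\otimes\ff_{q^m}$.
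By (T5) it is pure of some weight $w_i$, and the eigenvalues of $\Phi_i$ on $\omega(S_i)$ have this same weight. Now
$(\Lambda_{\Sigma}/J)\otimes L=\prod_i\End_L(\omega(S_i))$, and $\tau^{-m}$ acts on the $i$-th factor as conjugation by $\Phi_i$. Therefore
$$
S\otimes L=\bigoplus_i S_i\otimes_L\omega(S_i)^{\vee}
$$
compatibly with the $F^m$-structures. Each summand has weight $w_i-w_i=0$, which proves the claim.

The exact sequence $0\rightarrow J\rightarrow\Lambda_{\Sigma}\rightarrow\Lambda_{\Sigma}/J\rightarrow 0$ identifies $\Ext^1(S,S)$ with the space of continuous module maps
$f:J/J^2\rightarrow\Lambda_{\Sigma}/J$. Frobenius acts on it by $f\mapsto\tau^{-1}f\tau$. The trace form of the semisimple algebra $\Lambda_{\Sigma}/J$ is nondegenerate
and $\tau$-invariant. Composing $f$ with the trace, we identify $H^1_{\rig}(X,S^{\vee}\otimes S)$ with the continuous dual of $J/J^2$, and Frobenius with
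the transpose of $\tau$. By (T4), the space $J/J^2$ is finite-dimensional and the eigenvalues are as stated.
Finally, $J^c/J^{c+1}$ is a quotient of $(J/J^2)^{\otimes c}$.
\end{proof}

The following bound doesn't depend on the coefficient ring. We will apply it to all the infinitesimal neighborhoods of a point at once.

\begin{lemma}
\label{nilpotence}
Let $(V,\rho,\Phi)$ be an algebraic family over $R$, with $V$ of rank at most $r$ and with $\rho$ factoring through $\Lambda_{\Sigma}$. Then $\rho(J^{r^2})=0$.
\end{lemma}
\begin{proof}
We may replace $R$ by a local ring of $R\otimes_K\Kbar$. Let $\nn$ be the $\Kbar$-span of $\rho(J)$ in $\End_R(V)$. It is a finite-dimensional nilpotent algebra
without unit, stable under the $R$-linear operator $T(a)=\Phi^{-1}a\Phi$, and $\nn/\nn^2$ is a quotient of $(J/J^2)\otimes\Kbar$.
By Lemma \ref{weights}, $\nn$ is generated by generalized eigenvectors of $T$ whose eigenvalues have $\iota$-absolute value $>1$.

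If $\nn^c\neq 0$, some product $a_1\cdots a_c$ of these generators is nonzero. Then
$$
1,\quad a_1,\quad a_1a_2,\quad\ldots,\quad a_1\cdots a_c
$$
are nonzero generalized eigenvectors of $T$, with $c+1$ distinct eigenvalues $\alpha\in\Kbar$. For each of them $\alpha-T$ fails to be invertible on $\End_R(V)$.
So $\alpha$ is a root of the characteristic polynomial of $T$ over the residue field of $R$. This polynomial has degree at most $r^2$, hence $c<r^2$.
\end{proof}

\subsection{Presentation as a quotient}

Put $r:=n\deg(x)$. For a type $\Sigma$, consider the pairs
$$
\rho:\Lambda_{\Sigma}/J^{r^2}\rightarrow M_r,\qquad \Phi\in GL_r,
$$
where $\rho$ is an algebra homomorphism and \eqref{relation} holds. By Lemma \ref{weights} they form an affine scheme of finite type over $K$.
For $S\in\Sigma$, choose an idempotent $e_S\in\Lambda_{\Sigma}/J^{r^2}$ lifting the central idempotent of $\Lambda_{\Sigma}/J$ which corresponds to $S$.
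Let $Z_{\Sigma}$ be the open and closed subscheme on which every $\rho(e_S)$ has nonzero rank.

\begin{proposition}
\label{quotient}
We have $\Ll_n(X)=\coprod_{\Sigma}[Z_{\Sigma}/GL_r]$, where $GL_r$ acts by conjugation.
\end{proposition}
\begin{proof}
Consider an algebraic family of rank $n$ over $R$. By Lemma \ref{nilpotence}, $\rho$ factors through $\Lambda_{\Sigma'}/J^{r^2}$ for some type $\Sigma'$.
The rank of $\rho(e_S)$ is a locally constant function on $\Spec\, R$. It is compatible with base change, and independent of $\Sigma'$ and of the lift,
since lifts of idempotents are conjugate. Moreover $\rho(e_S)=0$ if and only if $S$ is not a module over $\rho(\Lambda)$.
So $\Spec\, R$ decomposes canonically into finitely many open and closed pieces, according to the set $\Sigma$ of those $S$ for which the rank is nonzero.
On such a piece $\Sigma$ is a type and $\rho$ factors through $\Lambda_{\Sigma}/J^{r^2}$. The family is then exactly a point of $[Z_{\Sigma}/GL_r]$.
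\end{proof}

\section{Families on affine space}
\label{sec-affinoid}

In this section and the next, $X=\aaa^d$ and $x$ is the origin. We use the frame $O:=W[t_1,\ldots,t_d]^{\dagger}$ with $\sigma(t_j)=t_j^q$.
Give $O_{\lambda}=K\langle t/\lambda\rangle$ its Gauss norm, and let $\Omega^{\cdot}_{\lambda}$ be its de Rham complex.
We always write $\mu=\lambda^q$. The map $\sigma:O_{\mu}\rightarrow O_{\lambda}$ is isometric. The inclusion $O_{\mu}\subset O_{\lambda}$ is a norm limit of
operators of finite rank, as one sees by truncating power series.

\subsection{Presentations and fibers}
\label{presentations}

A Frobenius module $E$ is given by finitely many matrices, so it is defined at some radius. Thus it has a {\em presentation} consisting of $\lambda>1$,
an idempotent $e\in M_{\nu}(O_{\mu,A})$ with image $E_{\mu}$, and matrices
$$
N\in e\,M_{\nu}(\Omega^1_{\mu,A})\,e,\qquad \Phi\in e\,M_{\nu}(O_{\lambda,A})\,\sigma(e).
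$$
Here $\nabla=e\circ\dd+N$ is integrable, and $\Phi$ is a horizontal isomorphism $\sigma^*E_{\mu}\rightarrow E_{\lambda}$.
We write $E_{\lambda'}$ for the image of $e$ at any radius $\lambda'\leq\mu$.

Grade $\Omega^{\cdot}_{\lambda}$ by $(\zz/q)^d$, giving $t_j$ and $\dd t_j$ the degree of the $j$-th basis vector. Then $\sigma^*$ is a topological isomorphism from
$\Omega^{\cdot}_{\mu}$ onto the part of degree zero. Since $\sigma(e)$ and $\sigma^*N$ have degree zero, the de Rham complex of $\sigma^*E_{\mu}$ is graded too.

Put $\omega(E):=E/(t_1,\ldots,t_d)E$, and let $H(E)$ be the module of horizontal sections. Since $O_A\subset A[[t]]$ and the characteristic is zero, the map
$$
H(E)\rightarrow\omega(E)
$$
is injective for any finite projective module with connection. In particular a horizontal map is determined by its fiber.

\begin{lemma}
\label{fullyfaithful}
For any Banach algebra $A$, the realization functor
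$$
\Alg(\aaa^d,A)\rightarrow\FMod(O,A)
$$
is fully faithful.
\end{lemma}
\begin{proof}
Let $M$ and $M'$ have fibers $V$ and $V'$, and let $f:M^{\an}\rightarrow (M')^{\an}$ be horizontal. Morphisms on both sides are determined by their fibers,
so it suffices to show that $\omega(f)$ is $\Lambda$-linear.

Choose a finite-dimensional quotient $\Lambda_0$ of $\Lambda$ through which both actions factor. Let $P$ and $P'$ be the isocrystals with fibers $\Lambda_0$ and
$\Hom_K(\Lambda_0,K)$. The actions give maps $P\otimes_K V\rightarrow M$ and $M'\rightarrow P'\otimes_K V'$, which are respectively surjective and injective on fibers.
Composing them with $f$ gives a horizontal map $g:(P\otimes V)^{\an}\rightarrow(P'\otimes V')^{\an}$.

For any isocrystal $Q$ we have $H((Q\otimes A)^{\an})=H(Q(O))\otimes_K A$, because $-\hot_K A$ preserves the kernel of $\nabla$ at each radius.
Taking $Q=P^{\vee}\otimes P'$ and using (T2), we find that $g$ lies in $\Hom(P,P')\otimes_K\Hom_A(V,V')$. So $\omega(g)$ is $\Lambda$-linear, and therefore so is $\omega(f)$.
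\end{proof}

\subsection{Equations for horizontal sections}

\begin{proposition}
\label{equations}
Let $A$ be affinoid and let $E$ be a Frobenius module. There are $A$-linear maps $\ell:A^a\rightarrow A^b$ and $s:A^a\rightarrow E$ such that,
for every ideal $I\subset A$, the map $s$ induces an isomorphism
$$
\ker(\ell\otimes A/I)\cong H(E/IE).
$$
\end{proposition}
\begin{proof}
Choose a presentation and put $\varphi(v):=\Phi(\sigma^*v)$. For $\lambda'\leq\lambda$, any $v\in E_{\lambda'}$ can be written uniquely as
$$
v=\sum_{i\in\{0,\ldots,q-1\}^d}t^i\varphi(v_i),\qquad v_i\in E_{(\lambda')^q}.
$$
Put $\psi(v):=v_0$. This is bounded and $A$-linear at each radius.

Suppose $v$ is horizontal. Because of the grading, each term $t^i\varphi(v_i)$ is horizontal. The terms with $i\neq 0$ vanish at the origin, so they are zero.
Thus $v=\varphi(\psi v)$, and $\psi v$ is horizontal with fiber $\omega(\Phi)^{-1}\omega(v)$. By Cayley-Hamilton there is a relation
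$1=\sum_{j\geq 1}c_j\,\omega(\Phi)^{-j}$ on $\omega(E)$, with finitely many $c_j\in A$. It follows that
$$
v=\kappa v,\qquad\mbox{where}\quad \kappa:=\sum_{j\geq 1}c_j\psi^j.
$$
The operator $\kappa$ maps $E_{\lambda'}$ into $E_{(\lambda')^q}$ for all $\lambda'\leq\lambda$. Iterating, we see that every horizontal section lies in $E_{\lambda}$.

On $E_{\lambda}$ the operator $\kappa$ factors through the inclusion $E_{\mu}\subset E_{\lambda}$. So we can write $\kappa=\xi\zeta+\varepsilon$, with bounded $A$-linear maps
$\zeta:E_{\lambda}\rightarrow A^a$ and $\xi:A^a\rightarrow E_{\lambda}$, and with $\|\varepsilon\|<1$. Put $s:=(1-\varepsilon)^{-1}\xi$.
The equation $v=\kappa v$ now reads $v=s(\zeta v)$. Therefore $s$ and $\zeta$ are inverse bijections between $H(E)$ and the module of $z\in A^a$ such that
$$
\zeta(sz)=z,\qquad\nabla(sz)=0.
$$
The reductions of the same operators give the same description of $H(E/IE)$. Expanding $\nabla(sz)$ as a power series, these conditions become a countable family of
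$A$-linear equations in $z$. As $A$ is noetherian, they are all linear combinations of finitely many of them, and these define $\ell$.
\end{proof}

\begin{corollary}
\label{formal}
Let $A$ be affinoid. Then $H(E)$ is a finite $A$-module, and its completion at a maximal ideal $\mm$ is $\varprojlim_j H(E/\mm^jE)$.
An element of $\omega(E)$ lies in $H(E)$ if and only if its image lies in $H(E/\mm^jE)$ for all $\mm$ and $j$.
\end{corollary}
\begin{proof}
Completion is exact on finite modules, and inverse limits preserve kernels. This gives the first statement. The second follows because membership in a submodule of a
finite module can be tested after completion at all maximal ideals.
\end{proof}

\subsection{Algebraization over an affinoid algebra}

\begin{theorem}
\label{affinoid}
If $A$ is affinoid, every object $E$ of $\FMod(O,A)$ is the realization of an algebraic family.
\end{theorem}
\begin{proof}
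Put $V:=\omega(E)$, and let $r$ be a bound for its rank. Let $\mm$ be a maximal ideal. The algebra $A/\mm^j$ is finite over $K$, so by (T2),
$E/\mm^jE$ is an overconvergent $F$-isocrystal with an action of $A/\mm^j$. In other words it is an algebraic family over $A/\mm^j$, with fiber $V/\mm^jV$.
Its simple constituents are those of $E/\mm E$, and they form a type $\Sigma_{\mm}$ independent of $j$.

For a type $\Sigma$, let $P_{\Sigma}$ be the $F$-isocrystal with fiber $\Lambda_{\Sigma}/J^{r^2}$ and Frobenius $\tau^{-1}$. Evaluating a horizontal map on the
element $1$ of this fiber gives
$$
{\rm ev}_{\Sigma}:H(P_{\Sigma}(O)^{\vee}\otimes E)\rightarrow V.
$$
Suppose $\Sigma_{\mm}\subset\Sigma$. By Lemma \ref{nilpotence}, every $V/\mm^jV$ is a module over $\Lambda_{\Sigma}/J^{r^2}$. So the evaluation map for $E/\mm^jE$ is bijective
for every $j$. By Corollary \ref{formal}, ${\rm ev}_{\Sigma}$ is then bijective after completion at $\mm$. Conversely, suppose ${\rm ev}_{\Sigma}$ is surjective modulo $\mm$.
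Then $V/\mm V$ is a sum of quotients of $\omega(P_{\Sigma})$, so $\Sigma_{\mm}\subset\Sigma$.

The images of the maps ${\rm ev}_{\Sigma}$ increase with $\Sigma$, and their union is $V$ because this is true at each maximal ideal. As $V$ is finitely generated,
some ${\rm ev}_{\Sigma}$ is surjective. For this type we have $\Sigma_{\mm}\subset\Sigma$ for all $\mm$, so ${\rm ev}_{\Sigma}$ is bijective.

The algebra $\Lambda_{\Sigma}/J^{r^2}$ acts on the isocrystal $P_{\Sigma}$ by right multiplication. Hence it acts on the left on the source of ${\rm ev}_{\Sigma}$, and we obtain
$\rho:\Lambda_{\Sigma}/J^{r^2}\rightarrow\End_A(V)$. Modulo each $\mm^j$ this is the action which we already had. In particular the relation \eqref{relation} with
$\omega(\Phi)$ holds modulo every $\mm^j$, so it holds. We get an algebraic family $M=(V,\rho,\omega(\Phi))$.

Modulo each $\mm^j$, the identity of $V$ extends to a horizontal isomorphism between $M^{\an}$ and $E$. Apply Corollary \ref{formal} to the Frobenius modules
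$\Hom(M^{\an},E)$ and $\Hom(E,M^{\an})$. It shows that the identity of $V$ extends to horizontal maps in both directions. These are mutually inverse and commute with Frobenius,
since both assertions can be checked on fibers.
\end{proof}

\section{Descent to affinoid coefficients}
\label{sec-mc}

Now $A$ is any Banach algebra. This section uses none of the results of \S \ref{facts}.

\subsection{The Maurer-Cartan equation}

Fix $\lambda$ and an idempotent $e$ as in \S \ref{presentations}. Put
$$
\Aa^i:=e\,M_{\nu}(\Omega^i_{\mu,A})\,e,\qquad \Bb^i:=e\,M_{\nu}(\Omega^i_{\lambda,A})\,\sigma(e),\qquad C^i:=\Aa^i\oplus\Bb^{i-1}.
$$
For $\eta=(N,\Phi)\in C^1$, define $\MC(\eta)\in C^2$ by
$$
\MC(\eta):=\left(e\,\dd e\,\dd e+e(\dd N)e+N^2,\;\;\Phi\,\sigma^*N-N\Phi-e(\dd\Phi)\sigma(e)\right).
$$
The two components are $\nabla^2$ and $\Phi\circ\sigma^*\nabla-\nabla\circ\Phi$. So a presentation with idempotent $e$ is a solution of the
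{\em Maurer-Cartan equation} $\MC(\eta)=0$ in which $\Phi$ is invertible.

The matrix $N$ induces connections on $\Aa$ and $\Bb$, which we also denote by $\nabla$. Define $D_{\eta}:C^i\rightarrow C^{i+1}$ by
$$
D_{\eta}(a,b):=(\nabla a,\;\Phi\,\sigma^*a-a\Phi-\nabla b).
$$
For $y=(a,b)\in C^1$ we have
\begin{equation}
\label{expand}
\MC(\eta+y)=\MC(\eta)+D_{\eta}y+Q(y),\qquad Q(y):=(a^2,\;b\,\sigma^*a-ab).
\end{equation}
A small element $u\in C^0$ gives an automorphism $g=e+u$ of $E_{\mu}$. It transforms a presentation $\eta$ into a presentation of an isomorphic Frobenius module,
\begin{equation}
\label{gauge}
\eta^u:=\left(N+g^{-1}\nabla u,\;g^{-1}\Phi\,\sigma(g)\right)=\eta+D_{\eta}u+G(u).
\end{equation}
Expanding $g^{-1}$ in a geometric series shows that $G$ has only terms of degree at least two in $u$. Thus $G(0)=0$, and for small $u,u'$ we have
$$
\|G(u)-G(u')\|\leq c\,\max(\|u\|,\|u'\|)\,\|u-u'\|
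$$
with some constant $c$. The same estimate holds for $Q$.

\subsection{Contraction modulo compact operators}

We need a class of operators which can be approximated using finitely many elements of $A$. For Banach spaces $\vv$ and $\vv'$ over $K$, a {\em uniform operator}
$\vv\hot A\rightarrow\vv'\hot A$ is an element of $\Hom_K(\vv,\vv')\hot_K A$, where $\Hom_K$ denotes the space of bounded maps.
We give it the tensor norm, which dominates the operator norm and is submultiplicative for composition.
A uniform operator is {\em compact} if it is a limit of finite sums $\sum f_i\otimes a_i$ with each $f_i$ of finite rank. The compact operators form a two-sided ideal.

Multiplication by an element of $O_{\lambda,A}$ is uniform. So each of $\Aa^i$, $\Bb^i$, $C^i$ is the image of a uniform idempotent $\pi$ on a space of the form $\vv\hot A$.
By a uniform operator between two such images we mean one of the form $\pi'f\pi$. The operator $D_{\eta}$ is uniform, and it depends on $\eta$ by a bounded affine map.

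\begin{proposition}
\label{contraction}
Every Frobenius module has a presentation $(e,\eta)$ for which there are uniform operators $h:C^i\rightarrow C^{i-1}$ and compact operators $\kappa:C^i\rightarrow C^i$ with
$$
D_{\eta}h+hD_{\eta}=1-\kappa.
$$
\end{proposition}
\begin{proof}
We begin with Dwork's trick. Let $i_j$ denote contraction with $t_j\partial/\partial t_j$. The Frobenius module $E$ is isomorphic to $(\sigma^m)^*E$, which has the presentation
$(\sigma^m(e),(\sigma^m)^*N,\sigma^m(\Phi))$ at the radius $\lambda^{1/q^m}$. We have $i_j\sigma^*=q\,\sigma^*i_j$, and $\sigma$ is isometric on functions. Taking $m$ large,
we may therefore assume that $\|i_jN\|\leq 1$ and $\|i_j\dd e\|\leq 1$ for all $j$. For $u\in\Aa^0$ we have
$$
\nabla u=\dd u+(N-\dd e)u-u(N+\dd e).
$$
So $\theta_j:=i_j\nabla$, acting on $\Aa^0$, is the restriction of a uniform operator of norm at most $1$ on $M_{\nu}(O_{\mu,A})$.

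Let $\Bb':=\sigma(e)M_{\nu}(\Omega^{\cdot}_{\lambda,A})\sigma(e)$ be the de Rham complex of $\End(\sigma^*E_{\mu})$. It is graded by $(\zz/q)^d$, and $\sigma^*$ identifies $\Aa$ with
the part of degree zero. We show that the other parts are contractible. Fix a degree $\gamma\neq 0$ and an index $j$ with $\gamma_j\neq 0$.
The part of degree $\gamma$ is the direct sum, over subsets $I\subset\{1,\ldots,d\}$, of the modules $t^a\sigma(\Aa^0)\,\dd t_I$, where
$a\in\{0,\ldots,q-1\}^d$ is determined by $\gamma$ and $I$. The Lie derivative $L:=\nabla i_j+i_j\nabla$ acts by
$$
L\left(t^a\sigma(u)\,\dd t_I\right)=t^a\sigma(bu+q\theta_ju)\,\dd t_I,
$$
where $b=a_j+1$ if $j\in I$ and $b=a_j$ otherwise. The integer $b$ is congruent to $\gamma_j$ modulo $q$, so $|q/b|<1$. Hence $L$ has a uniform inverse on this part, given by a geometric series.
Since $L$ commutes with $\nabla$, the operator $L^{-1}i_j$ is a contracting homotopy.

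Left multiplication by $\Phi$ is an isomorphism of complexes $\Bb'\rightarrow\Bb$, uniform in both directions. Put $\varphi(a):=\Phi\,\sigma^*a$. We have obtained a uniform map of complexes
$\psi:\Bb\rightarrow\Aa$ and a uniform operator $h_0$ of degree $-1$ on $\Bb$, such that
$$
\psi\varphi=1,\qquad h_0\varphi=0,\qquad\nabla h_0+h_0\nabla=1-\varphi\psi.
$$
Put $h(a,b):=(\psi b,-h_0b)$ and $D'(a,b):=(\nabla a,\varphi a-\nabla b)$. These identities give $D'h+hD'=1$. The difference $D'-D_{\eta}$ is the operator $(a,b)\mapsto(0,a\Phi)$.
It factors through the restriction from the radius $\mu$ to the radius $\lambda$, so it is compact. The proposition follows.
\end{proof}

\subsection{Approximation of a Banach algebra}

Let $R_{\alpha}$ run through the finitely generated $W$-subalgebras of the unit ball of $A$. Let $A_{\alpha}$ be the affinoid algebra whose unit ball is the $p$-adic completion of $R_{\alpha}$.
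We get a filtered system of maps $A_{\alpha}\rightarrow A_{\beta}\rightarrow A$ of norm at most $1$. They need not be injective.
We use the same letter for an element over $A_{\alpha}$ and for its images.

\begin{lemma}
\label{approx}
Every element of $A$ comes from some $A_{\alpha}$. If $\vv$ is a Banach space over $K$, the union of the images of the $\vv\hot A_{\alpha}$ is dense in $\vv\hot A$.
For $v\in\vv\hot A_{\alpha}$, the norm of $v$ over $A_{\beta}$ decreases to its norm over $A$ as $\beta$ increases.
\end{lemma}
\begin{proof}
The first two statements hold because $A=\bigcup R_{\alpha}[1/p]$. For the last one we may assume by density that $v\in\vv\otimes R_{\alpha}[1/p]$.
Its norm over $A$ is the infimum of $\max\|v_i\|\,\|a_i\|$ over the expressions $v=\sum v_i\otimes a_i$ in $\vv\otimes A$. Given such an expression, rescale it so that $\|a_i\|=1$, and choose
$\beta\geq\alpha$ with $a_i\in R_{\beta}$. The expression is valid in $\vv\otimes R_{\beta}[1/p]$, so the norm of $v$ over $A_{\beta}$ is at most $\max\|v_i\|$.
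\end{proof}

In particular, a strict upper bound for a norm which holds over $A$ also holds over some $A_{\beta}$. This applies to uniform operators as well as to vectors.

\subsection{Reduction to finitely many parameters}

\begin{theorem}
\label{descent}
Let $A$ be a Banach algebra and $E\in\FMod(O,A)$. There is an affinoid algebra $A'$ with a continuous homomorphism $A'\rightarrow A$, such that $E$ is the base change of
an object of $\FMod(O,A')$.
\end{theorem}
\begin{proof}
Choose a presentation as in Proposition \ref{contraction}. We first descend the idempotent. Approximate $e$ by a matrix $\tilde e$ over some $A_{\alpha}$. By Lemma \ref{approx} we can arrange
that over $A_{\alpha}$ the norm of $\tilde e^2-\tilde e$ is as small as we like, while the norm of $\tilde e$ is at most $\|e\|+1$. The iteration $z\mapsto 3z^2-2z^3$ then converges to an idempotent $e'$ over
$A_{\alpha}$ whose image is close to $e$. The matrix $ee'+(1-e)(1-e')$ is close to $1$, and conjugates $e'$ into $e$. Conjugating a presentation preserves the conclusion of
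Proposition \ref{contraction}. So we may assume that $e$ is defined over $A_{\alpha}$. The modules $C^i$ and the map $\MC$ are then defined over $A_{\beta}$ for all $\beta\geq\alpha$, and we write
$C^i(A_{\beta})$ for these modules.

Next, enlarge $\alpha$ and replace $h$ and $\kappa$ by close approximations defined over $A_{\alpha}$. Since $\kappa$ is compact, we can do this in such a way that
\begin{enumerate}
\item[(i)] for $i=0,1$, the module $\kappa(C^i)$ lies in the $A$-span of finitely many elements of $C^i(A_{\alpha})$;
\item[(ii)] the operator $\varepsilon:=1-\kappa-D_{\eta}h-hD_{\eta}$ has norm $<1/2$ on $C^0$ and on $C^1$.
\end{enumerate}
The operators $h$ and $\kappa$ are now fixed. Let $\delta>0$ be small. In the rest of the proof, $c$ denotes various constants independent of $\delta$.

Enlarging $\alpha$ again, choose $\eta_0\in C^1(A_{\alpha})$ with $\|\eta-\eta_0\|<\delta$. Put
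$$
\varepsilon_0:=1-\kappa-D_{\eta_0}h-hD_{\eta_0}\qquad\mbox{on}\;\;C^1.
$$
Over $A$ we have $\|\MC(\eta_0)\|<c\delta$, and $\|\varepsilon_0\|<1/2$ if $\delta$ is small. By Lemma \ref{approx} we may assume that these two inequalities hold over $A_{\alpha}$.

We now fix the gauge, by finding $u\in C^0$ such that
\begin{equation}
\label{slice}
h(\eta^u-\eta_0)=-\kappa u.
\end{equation}
Since $C^{-1}=0$, we have $hD_{\eta}+\kappa=1-\varepsilon$ on $C^0$. By \eqref{gauge}, the equation \eqref{slice} is therefore equivalent to
$$
u=\varepsilon u-h(\eta-\eta_0)-hG(u).
$$
For small $\delta$ the right hand side is a contraction of a ball of radius $c\delta$. So there is a solution with $\|u\|\leq c\delta$.

Put $y:=\eta^u-\eta_0$, so that $\|y\|\leq c\delta$. Since $\MC(\eta^u)=0$, formula \eqref{expand} gives $D_{\eta_0}y=-\MC(\eta_0)-Q(y)$. Substitute this and \eqref{slice} into the identity
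$y=\kappa y+D_{\eta_0}hy+hD_{\eta_0}y+\varepsilon_0y$. We get
\begin{equation}
\label{fixed}
y=z-h\,\MC(\eta_0)-hQ(y)+\varepsilon_0y,\qquad z:=\kappa y-D_{\eta_0}\kappa u.
\end{equation}
By (i), $z$ is a finite $A$-linear combination of elements of $C^1(A_{\alpha})$. Hence it is the image of an element $z_{\beta}\in C^1(A_{\beta})$ for some $\beta\geq\alpha$.
As $\|z\|<c\delta$, we may assume that $\|z_{\beta}\|<c\delta$.

Now regard $z_{\beta}$ as given, and the first equality of \eqref{fixed} as an equation for $y$. All its terms are defined over $A_{\beta}$. For small $\delta$ its right hand side is a contraction of a ball of
radius $c\delta$, both over $A_{\beta}$ and over $A$, and we can take this ball large enough to contain our $y$. So the equation has a solution $y_{\beta}\in C^1(A_{\beta})$, and by uniqueness over $A$
the image of $y_{\beta}$ is $y$. Thus $\eta^u$ is the image of
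$$
\eta_{\beta}:=\eta_0+y_{\beta}=(N_{\beta},\Phi_{\beta})\in C^1(A_{\beta}).
$$

The matrix $\Phi_{\beta}$ becomes invertible over $A$. Approximate its inverse by a matrix $\Psi=\sigma(e)\Psi e$ over a larger $A_{\beta}$. By Lemma \ref{approx} we may assume that
$\Phi_{\beta}\Psi-e$ and $\Psi\Phi_{\beta}-\sigma(e)$ have norm $<1$ over $A_{\beta}$. Then $\Phi_{\beta}$ is invertible over $A_{\beta}$.
Finally, the coefficients of the power series in $\MC(\eta_{\beta})$ lie in the kernel of $A_{\beta}\rightarrow A$. Let $A'$ be the quotient by this kernel. It is affinoid, and
$\eta_{\beta}$ presents a Frobenius module over $A'$ whose base change is isomorphic to $E$.
\end{proof}

\begin{corollary}
\label{affinespace}
For every Banach algebra $A$, realization is an equivalence
$$
\Alg(\aaa^d,A)\cong\FMod(O,A).
$$
\end{corollary}
\begin{proof}
It is fully faithful by Lemma \ref{fullyfaithful}. It commutes with change of coefficients, so it is essentially surjective by Theorems \ref{descent} and \ref{affinoid}.
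\end{proof}

\section{Algebraicity}
\label{sec-main}

\subsection{Small open sets}

\begin{lemma}
\label{smallcase}
If $U$ is small, realization is an equivalence
$$
\Alg(U,A)\cong\FIsoc(U,A).
$$
\end{lemma}
\begin{proof}
In characteristic $p$, an affine variety which has an \'etale map to $\aaa^d$ also has a finite \'etale map $f$ to $\aaa^d$.
This is Achinger's refinement \cite[\S 5]{Achinger} of a theorem of Kedlaya \cite{KedlayaCovers}.
Since $O$ is henselian along $p$, the cover $f:U\rightarrow\aaa^d$ lifts to a finite \'etale $O$-algebra $B$, and $\sigma$ extends uniquely to a Frobenius lift on $B$.
We have $B_A=B\otimes_OO_A$ and $O\otimes_{\sigma,O}B=B$.

The algebra $B_K$ is the value on $O$ of the $F$-isocrystal $f_*\Oo$. Restriction of scalars identifies $\FMod(B,A)$ with the category of $f_*\Oo$-modules in $\FMod(O,A)$.
By (T1), the functor $f_*$ likewise identifies $\Alg(U,A)$ with the category of $f_*\Oo$-modules in $\Alg(\aaa^d,A)$. Local freeness is the same condition on both sides, because
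the fiber of $f_*M$ at the origin is the sum of the fibers of $M$ over it.
Realization commutes with tensor products, so Corollary \ref{affinespace} shows that the composition
$$
\Alg(U,A)\rightarrow\FIsoc(U,A)\rightarrow\FMod(B,A)
$$
is an equivalence. The second functor is fully faithful by Lemma \ref{evaluation}, so both are equivalences.
\end{proof}

\subsection{Zariski glueing}

\begin{lemma}
\label{glue}
For any $K$-algebra $R$, the category $\Alg(X,R)$ is the limit of the categories $\Alg(U,R)$ over the small open sets $U$.
\end{lemma}
\begin{proof}
By (T3), all the restriction functors between the categories of ind-objects are fully faithful. So we only have to glue a compatible system $(M_U)$.
Fix $U_0$. The object $M_{U_0}$ is the union of its subobjects $P$ which belong to $\Tt(U_0)$. For each $U$, the restriction of $P$ to $U\cap U_0$ extends uniquely to a subobject of $M_U$, again by (T3).
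These extensions agree on overlaps, so by (T1) they glue to an object of $\Tt(X)$. The colimit over $P$ is an ind-object $M$ on $X$ which restricts to the system $(M_U)$.
The action of $R$ and the Frobenius structure extend to $M$ by full faithfulness. Local freeness can be checked at a closed point of $U_0$.
\end{proof}

\subsection{The algebraicity theorem}

\begin{theorem}
\label{main}
Let $X$ be a smooth, separated, geometrically connected variety over $\ff_q$. For every Banach algebra $A$, realization is an equivalence of tensor categories
$$
\Alg(X,A)\stackrel{\sim}{\rightarrow}\FIsoc(X,A),
$$
compatible with change of coefficients. The groupoid of objects of rank $n$ in $\FIsoc(X,A)$ is therefore the groupoid of $A$-points of the Artin stack
$$
\Ll_n(X)=\coprod_{\Sigma}\,[Z_{\Sigma}/GL_r],
$$
where each $Z_{\Sigma}$ is an affine scheme of finite type over $K$.
\end{theorem}
\begin{proof}
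Take the limit of the equivalences of Lemma \ref{smallcase}, using Lemma \ref{glue}. Then apply Proposition \ref{quotient}.
\end{proof}

\section{Applications}

\subsection{The rigid analytic stack}

Let $G$ be a reductive group over $K$. A {\em $G$-object} of $\FIsoc(X,A)$ is an exact $K$-linear tensor functor from ${\rm Rep}(G)$ to $\FIsoc(X,A)$, where exactness is tested on frames.
The $GL_n$-objects are the objects of rank $n$.

\begin{corollary}
\label{rigid}
The $G$-objects of $\FIsoc(X,A)$ are the $A$-points of an Artin stack $\Ll_G(X)$, which is a disjoint union of quotients $[Z/GL_r]$ with $Z$ affine of finite type.
On affinoid algebras this functor is the rigid analytic Artin stack $\coprod[Z^{\an}/GL_r^{\an}]$.
\end{corollary}
\begin{proof}
A sequence of algebraic families is exact if and only if it is exact on the fibers at $x$, and this holds if and only if its realization is exact.
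So Theorem \ref{main} identifies the $G$-objects of $\FIsoc(X,A)$ with those of $\Alg(X,A)$. Let $\Ll_G(X)$ be the functor of $G$-objects of $\Alg(X,R)$.

Embed $G$ in $GL_n$. As $GL_n/G$ is affine, it is a closed orbit in some representation $T$ of $GL_n$. A $G$-object is then an algebraic family $M$ of rank $n$,
together with a morphism from the unit object to the associated family $T(M)$ which takes values in the corresponding form of this orbit.
The last condition can be tested on any one fiber functor, in particular at $x$, so it is a closed condition. The morphisms from the unit object to $T(M)$ are the linear maps between the fibers which commute
with $\Lambda$ and $\Phi$, so they form a closed subscheme of a vector bundle. Hence $\Ll_G(X)\rightarrow\Ll_n(X)$ is affine of finite type, and this gives the first statement.

Vector bundles on ${\rm Sp}\,A$ are the finite projective $A$-modules, and sections of an affine $A$-scheme of finite type are the same as sections of its analytification.
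So $[Z/GL_r](\Spec\, A)=[Z^{\an}/GL_r^{\an}]({\rm Sp}\,A)$.
\end{proof}

\subsection{Fields of definition}

\begin{corollary}
\label{fields}
Every object of $\FIsoc(X,A)$ comes from an algebraic family over a finitely generated $K$-subalgebra of $A$.
If $\Omega$ is a complete algebraically closed extension of $K$, every irreducible object of $\FIsoc(X,\Omega)$ has the form $(E\otimes\Omega,\,c\,\Phi)$. Here $c\in\Omega^{\times}$, and
$(E,\Phi)$ is an overconvergent $F$-isocrystal with coefficients in a finite extension of $K$ inside $\Omega$.
\end{corollary}
\begin{proof}
The first statement holds because $\Ll_n(X)$ is locally of finite type. For the second, let $(V,\rho,\Phi)$ be the corresponding triple, and view $\Kbar$ as a subfield of $\Omega$.
Since $\rho(J)V$ is a proper subobject, it is zero. So $V$ is a module over $(\Lambda_{\Sigma}/J)\otimes\Omega$, and $\Phi$ permutes its isotypic components transitively.
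Let $m$ be their number. Write one of them as $S\otimes_{\Kbar}V'$, with $S$ a simple module over $(\Lambda_{\Sigma}/J)\otimes\Kbar$.

On this component $\Phi^m=\phi\otimes g$, where $\phi\in GL_{\Kbar}(S)$ implements $\tau^m$ and $g\in GL_{\Omega}(V')$. An eigenvector $v$ of $g$ gives a subobject
$\bigoplus_{i<m}\Phi^i(S\otimes\Omega v)$, so $V'=\Omega v$. After dividing $\Phi$ by an $m$-th root $c$ of the scalar $g$, the $\Kbar$-structure $\bigoplus_{i<m}\Phi^i(S\otimes v)$ is stable under $\Lambda$ and $\Phi$.
The resulting triple over $\Kbar$ is defined over a finite extension of $K$.
\end{proof}

Thus the Langlands correspondence of \cite{Abe} classifies the irreducible objects on a curve, up to constant twist, for all these fields of coefficients.

\subsection{Cohomology in families}

Suppose $X$ is affine, and let $B$ be a frame lifting $X$. By Theorem \ref{main} an object $E=M^{\an}$ has a value on $B$, even if $X$ isn't small. Its rigid cohomology is defined by the
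de Rham complex $E(B)\otimes\Omega^{\cdot}_B$. Kedlaya's finiteness theorem extends to this complex.

\begin{corollary}
For any Banach algebra $A$, the complex $E(B)\otimes\Omega^{\cdot}_B$ is a perfect complex of $A$-modules. Its formation commutes with derived base change along continuous homomorphisms of Banach algebras.
\end{corollary}
\begin{proof}
The complex $M(B)\otimes\Omega^{\cdot}_B$ is a bounded complex of flat $A$-modules, and it commutes with base change. So it suffices to show that it is pseudocoherent, and that its map to
$E(B)\otimes\Omega^{\cdot}_B$ is a quasiisomorphism.

First let $M=P\otimes A$, where $P$ is an overconvergent $F$-isocrystal. The de Rham complex of $P$ is a countable increasing union of Banach complexes $Y_{\lambda}$.
By (T4) its cohomology is represented by a finite-dimensional space $\mathscr H$ of cocycles, which lies in $Y_{\lambda}$ for $\lambda$ close to $1$.
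Fix such a $\lambda$. Every cocycle $z\in Y_{\lambda}$ can be written as $z=a+\nabla w$, with $a\in\mathscr H$ and with $w\in Y_{\lambda'}$ for some $\lambda'$. By Baire's theorem and the open mapping theorem,
one $\lambda'$ works for all $z$, and $a$ and $w$ can be chosen to be bounded linear functions of $z$. The function $a$ vanishes on coboundaries and is the identity on $\mathscr H$.
These identities survive $-\hot_KA$, which also preserves the space of cocycles. Hence the cohomology of $E(B)\otimes\Omega^{\cdot}_B$ is $\mathscr H\otimes A$, and both assertions hold in this case.

In general, let $\rho$ factor through $\Lambda_0=\Lambda_{\Sigma}/J^{r^2}$, and let $P$ be the $F$-isocrystal with fiber $\Lambda_0$. The bar resolution of the $\Lambda_0$-module $V$ gives a left resolution of $M$ by
objects $P\otimes V_i$, with each $V_i$ finite projective over $A$. It is split over $A$ on the fibers, so its kernels are locally free and it stays exact after realization. The de Rham complexes all have length $d$, so both
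assertions pass from the terms of the resolution to $M$.
\end{proof}

Theorem \ref{main} has no analogue for crystals without Frobenius structure. Let $A$ be the algebra of continuous functions $\zz_p\rightarrow K$, and let $a\in A$ be the inclusion.
The connection $\dd+a\,\dd t/t$ on ${\mathbb G}_m$ is overconvergent, because the binomial coefficients of $a$ have norm at most $1$. Its specializations include infinitely many nonisomorphic isocrystals of rank one,
whereas a locally free ind-object has only finitely many simple constituents.

\end{document}
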